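\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}

\title[The $u$-invariant of Laurent series fields]{The $u$-invariant of Laurent series fields over finite and $p$-adic fields}
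\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $d$, the fraction field of $k[[x_1,\dots,x_d]]$ has $u$-invariant $2^{d+1}$ if $k$ is a finite field of odd characteristic, and $2^{d+2}$ if $k$ is a $p$-adic field. We also determine the $u$-invariant of all its finitely generated extensions. The main step is a reduction theory for systems of quadratic forms over power series rings of arbitrary dimension.
\end{abstract}
\maketitle

\section*{Introduction}

The $u$-invariant $u(F)$ of a field $F$ of characteristic different from $2$ is the supremum of the dimensions of the anisotropic quadratic forms over $F$. It is $2$ for finite fields and $4$ for $p$-adic fields, that is, finite extensions of $\Q_p$. For fields built from these, one expects it to double with each new variable. For iterated Laurent series this is a theorem of Springer, and for function fields over finite fields it follows from Tsen--Lang theory (cf.\ \cite{Lam05}). Function fields over $p$-adic fields are much harder. Curves with $p\neq2$ were treated by Parimala and Suresh \cite{PS10} and by Harbater, Hartmann and Krashen \cite{HHK09}. The general case was deduced by Leep \cite{Lee13} from a theorem of Heath-Brown on systems of quadratic forms \cite{HB10}.

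This article concerns the local counterpart of a function field,
$$k((x_1,\dots,x_d)):=\Frac k[[x_1,\dots,x_d]].$$
For $d=2$ its quadratic forms are well understood (cf.\ \cite{CDLR82,COP02,HHK13,Lee13,Hu15}). By Weierstrass preparation the coefficients of a diagonal form may be taken to be polynomials in one variable, which leads back to a function field over $k((x_1))$. For $d\geq3$ this device leaves one with a function field over $k((x_1,\dots,x_{d-1}))$, and it cannot be repeated. Hu \cite{Hu15} proposed a formula in any number of variables, which for finite and $p$-adic $k$ predicts the value $2^du(k)$. For these fields and $d\geq 3$ we know of no finite upper bound in the literature. We prove the predicted equality.

\begin{introtheorem}[cf.\ Theorem \ref{thm:u}]\label{intro:u}
Let $k$ be a finite field of odd characteristic or a $p$-adic field, where $p=2$ is allowed. Let $A$ be an equicharacteristic excellent henselian local domain of dimension $d\geq1$ with residue field $k$. If $L$ is a finitely generated extension of $\Frac A$ of transcendence degree $m$, then
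$$u(L)=2^{d+m}u(k).$$
In particular $u(\F_p((x_1,\dots,x_d)))=2^{d+1}$ for odd $p$, and $u(\Q_p((x_1,\dots,x_d)))=2^{d+2}$ for all $p$.
\end{introtheorem}

The theorem applies, for instance, to the field of germs of $p$-adic meromorphic functions in $d$ variables. As in \cite{Lee13}, it is a consequence of a statement about systems.

\begin{introtheorem}[cf.\ Theorem \ref{thm:systems}]
Let $k$ be as in Theorem \ref{intro:u}. Any $r$ quadratic forms in more than $2^du(k)\,r$ variables over $k((x_1,\dots,x_d))$ have a non-trivial common zero in an extension of odd degree.
\end{introtheorem}

Over a discrete valuation ring one studies such systems by minimisation, a method used by Birch and Lewis \cite{BL65} and by Heath-Brown \cite{HB10}. If too many of the forms vanish on a subspace modulo the uniformiser, one shrinks the lattice of variables together with the lattice of values. A discriminant guarantees that the process stops. Over $R=k[[x_1,\dots,x_d]]$ the same process leaves the class of free modules and in general does not stop. We show that it does stop once the two lattices have been suitably modified along subsets of positive dimension.

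\begin{introtheorem}[cf.\ Theorem \ref{thm:model}]\label{intro:model}
Let $k$ be a perfect field of characteristic different from $2$, let $q\colon R^N\to R^r$ be a quadratic map, and let $\theta>2^dr/N$. After a purely inseparable base change, there are submodules $0\neq M\subset R^N$ and $I\subset R^r$ with $q(M)\subset I$, and a constant $C$, such that
$$\operatorname{length}(I/J)\leq\theta\operatorname{length}(M/W)+C$$
for all submodules $W\subset M$ and $J\subset I$ of finite colength with $q(W)\subset J$.
\end{introtheorem}

The proof is a descending induction over the fibres of the projections to $\Spec k[[x_1,\dots,x_j]]$, and each step costs a factor arbitrarily close to $2$. It uses a semistability condition in the spirit of geometric invariant theory, related to the $G$-stable rank of \cite{Der22}, together with Kempf's rationality argument \cite{Kem78}. Slicing ideals by the powers of one variable in order to compare lengths is familiar from Lech's inequality and from Mumford's work on stability of local rings \cite{Mum77}. Once Theorem \ref{intro:model} is known, minimisation produces a finite system over $k$. Heath-Brown's counting method gives a nonsingular zero of that system, and Newton's method lifts it.

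\section{Preliminaries}

\subsection{Systems and filtrations}
Throughout, $c,c'$ and $\theta$ denote positive rational numbers.

\begin{defn}
A \textbf{system} over a ring $A$ is a triple $E=(M,I,q)$, where $M$ and $I$ are finitely generated $A$-modules and $q\colon M\to I$ is a quadratic map. We write $B(v,w)=q(v+w)-q(v)-q(w)$ for its polar form. A \textbf{subsystem} is a pair of submodules $(W,J)$ with $q(W)\subset J$. It is \textbf{cofinite} if the lengths
$$a:=\ell(M/W),\qquad b:=\ell(I/J)$$
are finite. We call $E$ \textbf{$(c,C)$-bounded} if $b\leq ca+C$ for every cofinite subsystem, and \textbf{$c$-minimal} if it is $(c,0)$-bounded.
\end{defn}

If $A$ is given as an algebra over a field or a discrete valuation ring, lengths are taken over that base. Otherwise they are taken over $A$. We write $E_{A'}$ for the base change to an $A$-algebra $A'$. In all our uses either $2$ is invertible, so that $q$ and $B$ carry the same information, or $M$ is free.

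\begin{defn}
A \textbf{filtration} $\cF$ of $E$ consists of increasing sequences $(W_s)_{s\geq0}$ and $(J_s)_{s\geq0}$ of submodules of finite colength, eventually equal to $M$ and $I$, such that $B(W_s,W_t)\subset J_{s+t}$ for all $s,t$. We put
$$a(\cF):=\sum_{s}\ell(M/W_s),\qquad b(\cF):=\sum_s\ell(I/J_s),$$
and call $E$ \textbf{$c$-semistable} if $b(\cF)\leq c\,a(\cF)$ for all $\cF$. The \textbf{shift} $\cF[s]$ is the filtration $(W_{s+t},J_{2s+t})_{t\geq0}$.
\end{defn}

By taking preimages one sees that boundedness, minimality and semistability pass from $E$ to $E/\mathfrak bE$ for any ideal $\mathfrak b$. Over a finite product of rings, subsystems and filtrations decompose and $a,b$ are additive.

\begin{lem}\label{lem:basic}
Let $E$ be a system over a Noetherian ring $A$.
\begin{enumerate}[(i)]
\item If $E$ is $(c,C)$-bounded, then $ca-b$ attains its minimum on the cofinite subsystems, and every minimiser is a $c$-minimal system.
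\item If $2\in A^\times$ and $E$ is $c$-minimal, then $E$ is $2c$-semistable.
\item Let $A$ be local, $x\in\fm_A$, and let $(W,J)$ be a cofinite subsystem. The images of $(W:x^s)$ and $(J:x^s)$ form a filtration of $E/xE$ with the same invariants $a,b$ as $(W,J)$. In particular, if $E/xE$ is $c$-semistable, then $E$ is $c$-minimal.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The values of $ca-b$ are discrete and bounded below, and $a,b$ are additive in chains of subsystems.

(ii) Apply minimality to the subsystems $(W_s,J_{2s})$ and $(W_s,J_{2s+1})$ and sum over $s$.

(iii) We have $B((W:x^s),(W:x^t))\subset(J:x^{s+t})$. Multiplication by $x^s$ identifies $M/((W:x^s)+xM)$ with $x^s(M/W)/x^{s+1}(M/W)$, and likewise for $I$.
\end{proof}

\begin{lem}\label{lem:shift}
Given $c'>c$ and $C$, there is an integer $n\geq1$ with the following property. Let $2\in A^\times$ and let $\cF$ be a filtration of a $(c,C)$-bounded system. Then there is an $s$ such that $\ell(M/W_s)\leq n$, $\ell(I/J_{2s})\leq n$ and
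$$b(\cF)-2c'a(\cF)\leq b(\cF[s])-2c'a(\cF[s]).$$
\end{lem}
\begin{proof}
Put $a_t=\ell(M/W_t)$ and $b_t=\ell(I/J_t)$, so that $b_{2t+1}\leq b_{2t}\leq ca_t+C$. Choose $m\geq 1$ with $(c'-c)m\geq C$, and let $s$ be the first index with $a_s\leq m$. For $t<s$ we have $b_{2t}+b_{2t+1}\leq2c'a_t$, which gives the inequality. Any $n\geq\max(m,cm+C)$ will do.
\end{proof}

\subsection{Semistability in families}
Let $T$ be a Noetherian ring, $A$ a finite $T$-algebra and $E$ a system over $A$. For a $T$-algebra $T'$ we write $E_{T'}$ for the base change to $A\otimes_TT'$. Lengths are taken over $T'$ when this is a field or a discrete valuation ring. Part (ii) below is proved by Kempf's argument \cite{Kem78}.

\begin{prop}\label{prop:git}
Fix $c$.
\begin{enumerate}[(i)]
\item There is a closed subset $Z\subset\Spec T$ such that, for every homomorphism $T\to\Omega$ to an algebraically closed field, $E_\Omega$ fails to be $c$-semistable if and only if the kernel belongs to $Z$.
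\item If $T$ is a perfect field and $E$ is $c$-semistable, then $Z$ is empty.
\item Suppose that $x\in T$ vanishes on $Z$. Then there is a constant $C$ such that $E_\cO$ is $(c,C)$-bounded for every homomorphism $T\to\cO$ to a discrete valuation ring that sends $x$ to a uniformiser.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $M$ and $I$ are generated over $T$ by $n_0$ and $r_0$ elements. For $n\leq n_0$ and $r\leq r_0$ consider $\R^n\times\R^r$ with coordinates $w=(\alpha,\beta)$. Put $\phi(w)=\sum_h\beta_h-c\sum_i\alpha_i$, and let $\cL$ be the set of linear forms
$$\pm\alpha_i,\quad\pm\beta_h,\quad\alpha_{i'}-\alpha_i,\quad\beta_{h'}-\beta_h,\quad\beta_h-\alpha_i-\alpha_{i'}.$$
By a \emph{cone} we mean a set $\{w\mid L(w)\leq0\text{ for all }L\in\cL'\}$, where $\cL'\subset\cL$ contains all $-\alpha_i$ and $-\beta_h$. There are finitely many cones. In each cone on which $\phi$ takes a positive value, choose an integral point with $\phi>0$.

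For a chosen point $w$, let $\cZ_w$ be the $T$-scheme of pairs of flags of $A$-submodules $(W_s),(J_s)$ with $B(W_s,W_t)\subset J_{s+t}$, such that $M/W_s$ and $I/J_s$ are locally free of ranks $\#\{i\mid\alpha_i>s\}$ and $\#\{h\mid\beta_h>s\}$. It is closed in a product of Grassmannians of quotients of $M$ and $I$, hence projective over $T$. Let $\cZ$ be the disjoint union of the $\cZ_w$, and let $Z$ be its image in $\Spec T$.

(i) Bases $(e_i)$ of $M_\Omega$ and $(f_h)$ of $I_\Omega$ determine a cone as follows. We impose $\alpha_{i'}\leq\alpha_i$ if $e_{i'}$ occurs in $ye_i$ for some $y\in A$, and similarly for $\beta$. We impose $\beta_h\leq\alpha_i+\alpha_{i'}$ if $f_h$ occurs in $B(e_i,e_{i'})$. A point $w\geq 0$ lies in this cone exactly when the subspaces
$$W_s=\langle e_i\mid\alpha_i\leq s\rangle,\qquad J_s=\langle f_h\mid\beta_h\leq s\rangle\qquad(s\in\R_{\geq0})$$
are $A$-stable and satisfy $B(W_s,W_t)\subset J_{s+t}$. We then call them a \emph{real filtration}. Integral points give filtrations with $b-ca=\phi(w)$, and every filtration arises in this way. Hence $E_\Omega$ fails to be $c$-semistable if and only if $\cZ(\Omega)\neq\emptyset$.

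(ii) Suppose that $E_{\overline T}$ is not $c$-semistable. The number $\phi(w)-\frac12\|w\|^2$ depends only on the real filtration. On each cone it attains its maximum at a single point, which is rational. So it attains a positive maximum on the real filtrations of $E_{\overline T}$. Any two real filtrations are split by common bases. By convexity of the corresponding cone and strict concavity, the maximising real filtration is therefore unique. It is thus Galois invariant and descends to $T$. Clearing denominators in $w$ gives a filtration of $E$ with $b>ca$.

(iii) The function $x$ is nilpotent on $\cZ$, say $x^{D-1}=0$ with $D\geq2$. Let $(W,J)$ be a cofinite subsystem of $E_\cO$. By the elementary divisor theorem there are generators $e_1,\dots,e_{n_0}$ of $M_\cO$ and $f_1,\dots,f_{r_0}$ of $I_\cO$ that induce isomorphisms
$$M_\cO/W\cong\bigoplus_i\cO/x^{\alpha_i},\qquad I_\cO/J\cong\bigoplus_h\cO/x^{\beta_h}.$$
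Write $e_i^*$ and $f_h^*$ for the coordinate maps, and put $w=(\alpha,\beta)$, so that $\phi(w)=b-ca$. Since $x^{\alpha_i}e_i\in W$ and $x^{\beta_h}f_h\in J$, for $y\in A$ the elements
\begin{equation}\label{eq:coordinates}
e_{i'}^*(ye_i),\qquad f_{h'}^*(yf_h),\qquad f_h^*(B(e_i,e_{i'}))
\end{equation}
are divisible by $x^{\alpha_{i'}-\alpha_i}$, $x^{\beta_{h'}-\beta_h}$ and $x^{\beta_h-\alpha_i-\alpha_{i'}}$ respectively, whenever the exponent is positive.

Consider the cone defined by $\cL'=\{L\in\cL\mid L(w)<D\}$. Suppose that $\phi$ takes a positive value on it, and let $w'=(\alpha',\beta')$ be its chosen point. For $L\in\cL$, the inequality $L(w')>0$ implies $L(w)\geq D$. In particular $e_i^*$ can be reduced modulo $x^D$ when $\alpha_i'>0$, and $f_h^*$ can be when $\beta_h'>0$. For $s\geq0$, let $W_s'\subset M_\cO/x^D$ be the common kernel of the $e_i^*\bmod x^D$ with $\alpha_i'>s$, and define $J_s'$ likewise. The quotients are free over $\cO/x^D$, and $W'_s$ is spanned by the $e_i$ with $\alpha_i'\leq s$. By the divisibility of the elements \eqref{eq:coordinates}, these flags form an $\cO/x^D$-valued point of $\cZ_{w'}$. This contradicts $x^{D-1}=0$ on $\cZ$.

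So $\phi\leq0$ on the cone. By Farkas' lemma $\phi=\sum_{L\in\cL'}\mu_LL$, with constants $\mu_L\geq0$ that depend only on $\cL'$. Hence $b-ca\leq D\sum_L\mu_L$. As there are finitely many sets $\cL'$, this bound is uniform.
\end{proof}

\subsection{Formal fibres}
Until the end of Section \ref{sec:models}, let $k$ be a perfect field of characteristic different from $2$. For $d\geq1$ and $0\leq j\leq d$ put
$$R=k[[x_1,\dots,x_d]],\qquad S_j=k[[x_1,\dots,x_j]].$$
A \textbf{point} is a $k$-algebra homomorphism $z\colon R\to\Omega$ to an algebraically closed field. We say that $z$ belongs to a subset of $\Spec R$ if its kernel does. It lies \textbf{over the origin} if its kernel is $\fm_R$.

\begin{defn}
Let $z_j\colon R\to\Omega[[\xi_{j+1},\dots,\xi_d]]$ be the homomorphism that sends $f$ to the series obtained by applying $z$ to the coefficients of
$$f(x_1,\dots,x_j,x_{j+1}+\xi_{j+1},\dots,x_d+\xi_d)\in R[[\xi_{j+1},\dots,\xi_d]].$$
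The \textbf{$j$-th fibre} $E_{z,j}$ of a system $E$ over $R$ is its base change along $z_j$.
\end{defn}

Thus $E_{z,j}=E_{z,j-1}/\xi_jE_{z,j-1}$. We call a polynomial over a local ring \emph{distinguished} if it is monic and its other coefficients lie in the maximal ideal.

\begin{lem}\label{lem:taylor}
Let $S_j\to T$ be a local homomorphism to a complete Noetherian local ring. For $j<l\leq d$ let $P_l\in T[x_l]$ be distinguished, and consider the $R$-algebra
$$A=T[[x_{j+1},\dots,x_d]]/(P_{j+1},\dots,P_d).$$
Let $\tau\colon T\to\Omega$ be a homomorphism to an algebraically closed field. Then $E_A\otimes_T\Omega$ is the product, over the extensions $A\to\Omega$ of $\tau$, of the systems
$$E_{z,j}/(\xi_{j+1}^{m_{j+1}},\dots,\xi_d^{m_d}).$$
Here $z$ is the composite $R\to A\to\Omega$, and $m_l$ is the multiplicity of $z(x_l)$ as a root of $\tau(P_l)$.
\end{lem}
\begin{proof}
By Weierstrass division, $A=T[x_{j+1},\dots,x_d]/(P_l)_l$. So $A\otimes_T\Omega$ is the product of the rings $\Omega[\xi]/(\xi_l^{m_l})_l$, with $x_l\mapsto z(x_l)+\xi_l$. Taylor expansion at the given extension of $\tau$ also defines a $T$-algebra homomorphism from $A$ to this factor, and its restriction to $R$ is the reduction of $z_j$. The two homomorphisms agree on the $x_l$, hence coincide.
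\end{proof}

\begin{lem}\label{lem:specialise}
If $E_{z,j}$ is $(c,C)$-bounded for all points over the origin, then it is $(c,C)$-bounded for all points.
\end{lem}
\begin{proof}
Given $z$, choose a valuation ring $V$ of $\Omega$ that dominates $z(R)$. Its residue field is algebraically closed, and the reduction $z^0$ of $z$ is a point over the origin. Let $(W,J)$ be a cofinite subsystem of $E_{z,j}$, with quotients killed by $(\xi)^m$. The map $z_j$ makes $A=V[\xi]/(\xi)^m$ an $R$-algebra. The images of $M_A$ and $I_A$ in the two quotients are finitely generated and torsion-free over $V$, so they are free of ranks $a$ and $b$. The kernels form a subsystem of $E_A$. Reduction modulo $\fm_V$ gives a subsystem of $E_{z^0,j}/(\xi)^m$ with the same invariants $a,b$.
\end{proof}

\section{Existence of bounded models}\label{sec:models}

\begin{defn}
A system $E$ over $R$ has \textbf{property $\mathrm P(j,c)$} if the following hold.
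\begin{enumerate}[(a)]
\item There is a constant $C$ such that $E_{z,j}$ is $(c,C)$-bounded for all points $z$ over the origin, and hence for all points by Lemma \ref{lem:specialise}.
\item There is a closed subset $Y\subset\Spec R$, finite over $S_j$, such that $E_{z,j}$ is $c$-minimal for all $z\notin Y$.
\end{enumerate}
\end{defn}

Every system has $\mathrm P(d,c)$ for every $c$. Indeed, one can take $Y=\Spec R$ and let $C$ be the number of generators of $I$. Our goal is to reach $j=0$.

We call a continuous $k$-algebra endomorphism $\sigma$ of $R$ \emph{$j$-admissible} if it fixes $x_{j+1},\dots,x_d$ and acts on $S_j$ as a composite of automorphisms and, in characteristic $p$, of the substitution $(x_1,\dots,x_j)\mapsto(x_1^p,\dots,x_j^p)$. Such a $\sigma$ is finite and injective, and it induces a purely inseparable extension of $\Frac R$. Since $(\sigma^*E)_{z,j}=E_{z\circ\sigma,j}$, base change along $\sigma$ preserves $\mathrm P(j,c)$.

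\subsection{The inductive step}
Let $j\geq1$. We first improve the fibres over the generic point of $S_j$.

\begin{lem}\label{lem:generic}
Let $E$ have $\mathrm P(j,c)$. After a $j$-admissible base change, there is a subsystem $E'=(M',I')$, equal to $E$ outside a closed subset finite over $S_j$, such that
\begin{equation}\label{eq:star}
\begin{gathered}
E'\text{ has }\mathrm P(j,c),\text{ and}\\
E'_{z,j}\text{ is $2c$-semistable whenever $z$ is injective on $S_j$.}
\end{gathered}\tag{$*$}
\end{equation}
If $j=d$, $E=(R^N,R^r,q)$ and $c=r/N$, one can arrange that $M'\neq0$.
\end{lem}
\begin{proof}
Enlarging $Y$, we may assume that $Y=V(\fa)$, where $\fa=(P_{j+1},\dots,P_d)$ with $P_l\in S_j[x_l]$ distinguished. Let $F=\Frac S_j$, let $F'$ be its perfect closure, and put
$$\widehat A=\varprojlim_m\,(R/\fa^m)\otimes_{S_j}F'=\varprojlim_mF'[x_{j+1},\dots,x_d]/\fa^m.$$
This is a Noetherian $F'$-algebra whose Jacobson radical contains $\fa$. It is flat over $R$ by the local criterion \cite[Theorem 22.3]{Mat86}.

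The quotients attached to a cofinite subsystem of $E_{\widehat A}$ are killed by powers of the $P_l$. By Lemma \ref{lem:taylor}, over $\overline F$ they decompose into the quotients attached to cofinite subsystems of the fibres $E_{z,j}$. Here $z$ runs through a fixed finite set, namely the $\overline F$-valued points of $Y$ that extend $S_j\subset\overline F$. So $E_{\widehat A}$ is $(c,C')$-bounded for some $C'$. By Lemma \ref{lem:basic}(i) we may choose a cofinite subsystem that minimises $ca-b$, and it is $c$-minimal.

This subsystem is given by a pair of subspaces of $(E/\fa^mE)\otimes_{S_j}F'$ for some $m$. A $j$-admissible base change replaces $F$ by $F^{1/p^e}$, so we may assume that these subspaces are defined over $F$. Let $E'$ be their preimage in $E$. It contains $\fa^mE$, and by flatness $E'_{\widehat A}$ is the chosen minimiser.

By Lemma \ref{lem:basic}(ii), $E'_{\widehat A}$ is $2c$-semistable, and so are its reductions modulo powers of the $P_l$. Proposition \ref{prop:git}(ii) and Lemma \ref{lem:taylor} now show that $E'_{z,j}$ is $2c$-semistable for every $z\in Y$ that is injective on $S_j$. For $z\notin Y$ we have $E'_{z,j}=E_{z,j}$, which is $c$-minimal and hence $2c$-semistable. In particular $E'$ satisfies (b).

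To check (a), note that $Y$ meets $\Spec R/(x_1,\dots,x_j)$ at most in the closed point. So for $z$ over the origin, the kernels and cokernels of $E'_{z,j}\to E_{z,j}$ have length at most some $C_0$ independent of $z$. The image of a cofinite subsystem with invariants $a,b$ is a cofinite subsystem with invariants $a'\leq a+C_0$ and $b'\geq b-C_0$. This gives (a).

In the case of the last assertion, $\widehat A=F'$. A subsystem with $W=0$ has $ca-b=r-b\geq0$, while the whole system has $ca-b=0$. So there is a minimiser with $W\neq0$.
\end{proof}

\begin{lem}\label{lem:locus}
Let $E$ satisfy \eqref{eq:star} and let $c'>c$. The points $z$ for which $E_{z,j}$ is not $2c'$-semistable are the points of a closed subset $Z\subset\Spec R$. After an automorphism of $S_j$, the set $Z$ is finite over $S_{j-1}$.
\end{lem}
\begin{proof}
Take $n$ as in Lemma \ref{lem:shift}. If $E_{z,j}$ has a filtration with $b>2c'a$, then it has one whose quotients all have length at most $n$. Hence $E_{z,j}$ is $2c'$-semistable if and only if $E_{z,j}/(\xi)^n$ is. The latter systems are the geometric fibres of a single system over the finite $R$-algebra $R[\xi]/(\xi)^n$, namely the base change of $E$ along Taylor expansion. So $Z$ is closed by Proposition \ref{prop:git}(i).

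By Lemma \ref{lem:basic}(ii) we have $Z\subset Y$, so $Z$ is finite over $S_j$. By \eqref{eq:star} its image misses the generic point, so some non-zero $g\in S_j$ vanishes on $Z$. After a substitution $x_i\mapsto x_i+x_j^{e_i}$ for $i<j$, we have $g(0,\dots,0,x_j)\neq0$. Then $S_j/(g)$ is finite over $S_{j-1}$.
\end{proof}

\begin{lem}\label{lem:step}
Let $E$ satisfy \eqref{eq:star}, let $c'>c$, and suppose that the set $Z$ of Lemma \ref{lem:locus} is finite over $S_{j-1}$. Then $E$ has $\mathrm P(j-1,2c')$.
\end{lem}
\begin{proof}
For $z\notin Z$, the system $E_{z,j-1}$ is $2c'$-minimal by Lemma \ref{lem:basic}(iii). This proves (b).

For (a), let $z\colon R\to\Omega$ lie over the origin. Write $x=x_j$ and $\cO=\Omega[[x]]$, so that $E_{z,j-1}$ is the base change of $E$ to $\cO[[x_{j+1},\dots,x_d]]$. We must bound $b-2c'a$ on its cofinite subsystems $(W,J)$, independently of $\Omega$.

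Let $\cF$ be the filtration of $E_{z,j}$ attached to $(W,J)$ by Lemma \ref{lem:basic}(iii). Then $\cF[s]$ is the filtration attached to the subsystem $((W:x^s),(J:x^{2s}))$. By Lemma \ref{lem:shift} we may therefore assume that both quotients, by $W$ and by $J$, are generated over $\cO$ by at most $n$ elements, where $n$ depends only on $c,c',C$. For $l>j$ the variable $x_l$ acts nilpotently on these quotients. By Cayley--Hamilton, both are killed by a distinguished polynomial in $\cO[x_l]$ of degree $2n$.

We now pass to the universal such polynomials. Let
$$T=k[[x,\ t_{l,i}\mid j<l\leq d,\ 0\leq i<2n]],\qquad P_l=x_l^{2n}+\sum_it_{l,i}x_l^i.$$
Let $S_j\to T$ send $x_1,\dots,x_{j-1}$ to $0$ and $x_j$ to $x$, and let $A$ be the finite $T$-algebra of Lemma \ref{lem:taylor}. For a suitable local homomorphism $T\to\cO$ with $x\mapsto x$, the subsystem $(W,J)$ is the preimage of a subsystem of $E_A\otimes_T\cO$ with the same invariants.

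Let $\tau\colon T\to\Omega'$ be a homomorphism to an algebraically closed field with $\tau(x)\neq0$. By Lemma \ref{lem:taylor}, $E_A\otimes_T\Omega'$ is a product of reductions of fibres $E_{z',j}$, where $z'$ kills $x_1,\dots,x_{j-1}$ but not $x_j$. Since $Z$ is finite over $S_{j-1}$, no such $z'$ belongs to $Z$. So $E_A\otimes_T\Omega'$ is $2c'$-semistable. Proposition \ref{prop:git}(iii) now bounds $b-2c'a$ by a constant that depends only on $E_A$ and $c'$.
\end{proof}

\subsection{Conclusion of the induction}

\begin{thm}\label{thm:model}
Let $N,r\geq1$, let $q\colon R^N\to R^r$ be a quadratic map, and let $\theta>2^dr/N$. There are a finite injective $k$-algebra endomorphism $\sigma$ of $R$, inducing a purely inseparable extension of $\Frac R$, a subsystem $E=(M,I)$ of $(R^N,R^r,\sigma^*q)$ with $M\neq0$, and a constant $C$, such that $E\otimes_kk'$ is $(\theta,C)$-bounded for every finite extension $k'/k$.
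\end{thm}
\begin{proof}
Choose rational numbers $c_d=r/N,\ c_{d-1},\dots,\ c_0=\theta$ with $c_{j-1}>2c_j$. The system $(R^N,R^r,q)$ has $\mathrm P(d,c_d)$. For $j=d,\dots,1$, apply Lemmas \ref{lem:generic}, \ref{lem:locus} and \ref{lem:step} with $c=c_j$ and $c'=c_{j-1}/2$. This gives a subsystem of a base change with property $\mathrm P(0,\theta)$.

The module $M$ is non-zero after the first step. The later steps do not change its rank, since for $j<d$ a closed subset finite over $S_j$ misses the generic point. Finally, condition (a) for $j=0$ says that the base change of $E$ to $\overline k[[x_1,\dots,x_d]]$ is $(\theta,C)$-bounded, and a cofinite subsystem over $k'$ extends to one over $\overline k$ with the same invariants.
\end{proof}

\section{Nonsingular zeros of minimal systems}

\begin{defn}
A \textbf{nonsingular zero} of a system $(M,I,q)$ is an element $v\neq0$ of $M$ with $q(v)=0$ and $B(v,M)=I$.
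\end{defn}

\begin{lem}\label{lem:hensel}
Let $E$ be a system over a complete Noetherian local ring $(A,\fm)$. Every nonsingular zero of $E/\fm E$ lifts to a nonsingular zero of $E$.
\end{lem}
\begin{proof}
Any lift $v$ has $q(v)\in\fm I$, and $B(v,M)=I$ by Nakayama's lemma. If $q(v)\in\fm^eI$ with $e\geq1$, choose $w\in\fm^eM$ with $B(v,w)=-q(v)$. Then $q(v+w)=q(w)\in\fm^{2e}I$. Iterate and pass to the limit.
\end{proof}

The next result is a variant of the theorem on finite fields in \cite{HB10}, and it is proved by Heath-Brown's method. We give the argument in the form needed here. Characteristic $2$ is allowed.

\begin{prop}\label{prop:count}
Let $\theta<1/2$, $n\geq1$ and $r\geq0$. Let $(V,U,q)$ be a $\theta$-minimal system over a finite field $\F$ with $Q$ elements, with $\dim V=n$ and $\dim U=r$. If $Q$ is sufficiently large in terms of $n,r,\theta$, then the system has a nonsingular zero.
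\end{prop}
\begin{proof}
We may assume that $r\geq1$. Implied constants depend only on $n$ and $r$. For subspaces $\Lambda\subset U^*$ and $W\subset V$, minimality says that
\begin{equation}\label{eq:minimal}
\lambda q|_W=0\text{ for all }\lambda\in\Lambda\quad\Longrightarrow\quad\dim\Lambda\leq\theta\codim W.
\end{equation}
We also use the following consequence of B\'ezout's theorem. A subscheme of $U^*$ defined by equations of bounded degree has $O(Q^s)$ rational points at which the tangent space has dimension at most $s$. Indeed, these points lie on components of dimension at most $s$, whose total degree is bounded.

\emph{Zeros on a subspace.} Let $W\subset V$ have codimension $\rho$, and let $\psi$ be a non-trivial additive character of $\F$. The number of zeros of $q$ in $W$ is
$$\nu(W)=Q^{-r}\sum_{\mu\in U^*}G(\mu),\qquad G(\mu)=\sum_{w\in W}\psi(\mu q(w)).$$
Let $W_\mu$ be the radical of $\mu B|_W$ and put $\rho'=\dim W/W_\mu$. Then
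$$|G(\mu)|^2=|W|\sum_{w\in W_\mu}\psi(\mu q(w)).$$
On $W_\mu$ the function $\mu q$ vanishes in odd characteristic, and is the square of a linear form in characteristic $2$. So $G(\mu)=0$ unless $\mu q|_{W_\mu}=0$, and in that case $|G(\mu)|=Q^{n-\rho-\rho'/2}$.

We count the $\mu$ with $\mu q|_{W_\mu}=0$ and a given $\rho'$. Fix a basis of $W$. The symmetric matrix of $\mu B|_W$ has a non-zero principal minor of size $\rho'$, belonging to a coordinate subspace $H\subset W$. On the open subset of $U^*$ where this minor is invertible, the orthogonal complement of $H$ in $W$ has a basis given by rational functions of $\mu$ of bounded degree. Our condition is that $\mu q$ vanish on this complement. At a solution $\mu$ the complement is the radical $W_\mu$, so its variation contributes nothing to first order. The tangent space is therefore $\{\mu'\mid\mu'q|_{W_\mu}=0\}$, of dimension at most $\theta(\rho+\rho')$ by \eqref{eq:minimal}. Thus there are $O(Q^{\theta(\rho+\rho')})$ such $\mu$. Since $\theta<1/2$, summing over $\rho'$ gives
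\begin{equation}\label{eq:subspace}
\nu(W)=O(Q^{n-r-(1-\theta)\rho}).
\end{equation}
For $W=V$, the only contribution with $\rho'=0$ is that of $\mu=0$, again by \eqref{eq:minimal}. Hence
\begin{equation}\label{eq:total}
\nu(V)=Q^{n-r}\bigl(1+O(Q^{\theta-1/2})\bigr).
\end{equation}

\emph{Singular zeros.} For $\lambda\in U^*$ let $V_\lambda$ be the radical of $\lambda B$, and put
$$\Lambda_\lambda=\{\lambda'\mid\lambda'B(V_\lambda,V_\lambda)=0\},\qquad W(\lambda)=\{v\in V_\lambda\mid\lambda'q(v)=0\text{ for all }\lambda'\in\Lambda_\lambda\}.$$
The set $W(\lambda)$ is a linear subspace, because each $\lambda'q|_{V_\lambda}$ is zero or the square of a linear form. It contains every zero of $q$ in $V_\lambda$. If it has codimension $\rho$ in $V$, then $\dim\Lambda_\lambda\leq\theta\rho$ by \eqref{eq:minimal}. Now $\Lambda_\lambda$ is the tangent space at $\lambda$ to the determinantal scheme $\{\lambda'\mid\operatorname{rank}\lambda'B\leq\operatorname{rank}\lambda B\}$. So there are $O(Q^{\theta\rho})$ elements $\lambda$ with a given $\rho$. By \eqref{eq:subspace}, the number of pairs $(\lambda,v)$ with $v\in V_\lambda$ and $q(v)=0$ is
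$$\sum_\rho O(Q^{n-r-(1-2\theta)\rho})=O(Q^{n-r}).$$
A zero $v$ with $B(v,V)\neq U$ occurs in at least $Q$ such pairs. There are therefore $O(Q^{n-r-1})$ such zeros, and the assertion follows from \eqref{eq:total}.
\end{proof}

\begin{cor}\label{cor:finite}
Let $A$ be a complete Noetherian local ring with finite residue field, and let $A_e$ be its finite \'etale local extension of degree $3^e$. Let $E$ be a system over $A$ such that $M$ has infinite length. Suppose that all $E_{A_e}$ are $(\theta,C)$-bounded, for fixed $C$ and $\theta<1/2$. Then, for some $e$, a cofinite subsystem of $E_{A_e}$ has a nonsingular zero.
\end{cor}
\begin{proof}
Minimise $\theta a-b$ over all $e$ and all cofinite subsystems of $E_{A_e}$. The base change of a minimiser to any larger $A_e$ is again a minimiser, hence $\theta$-minimal. Its reduction is a $\theta$-minimal system over the residue field, with dimensions independent of $e$. Its first module is non-zero, as $M$ has infinite length. For large $e$, apply Proposition \ref{prop:count} and Lemma \ref{lem:hensel}.
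\end{proof}

\begin{cor}\label{cor:padic}
Let $k$ be a $p$-adic field and $\theta<1/4$. Every $\theta$-minimal system $(V,U,q)$ over $k$ with $V\neq0$ has a nonsingular zero over an unramified extension of $k$ of $3$-power degree.
\end{cor}
\begin{proof}
By Lemma \ref{lem:basic}(ii) and Proposition \ref{prop:git}(ii), the system is $2\theta$-semistable over $\overline k$. Choose $\cO_k$-lattices $M\subset V$ and $I\subset U$ with $q(M)\subset I$. By Proposition \ref{prop:git}(iii) with $T=A=\cO_k$, their base changes to the unramified extensions of $\cO_k$ are $(2\theta,C)$-bounded for a single $C$. Now apply Corollary \ref{cor:finite}.
\end{proof}

\section{Computation of the $u$-invariant}

In this section $k$ is a finite field of odd characteristic or a $p$-adic field, and $d\geq1$. Let $k_e$ be the extension of $k$ of degree $3^e$, taken unramified in the $p$-adic case. Let $\cK$ be the perfect closure of $\bigcup_ek_e((x_1,\dots,x_d))$. It is a union of finite normal extensions of $k((x_1,\dots,x_d))$ of odd degree.

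\begin{thm}\label{thm:systems}
Any $r\geq1$ quadratic forms in $N>2^du(k)\,r$ variables over $\cK$ have a non-trivial common zero in $\cK$.
\end{thm}
\begin{proof}
The coefficients lie in some $k_e((x_1,\dots,x_d))$ or, in characteristic $p$, in some $k_e((x_1^{1/p^f},\dots,x_d^{1/p^f}))$. After renaming and clearing denominators, the forms define a quadratic map $q\colon R^N\to R^r$. Choose $\theta$ with $2^dr/N<\theta<1/u(k)$, and let $\sigma$ and $E$ be as in Theorem \ref{thm:model}. The field extension defined by $\sigma$ embeds in $\cK$. It therefore suffices to find a non-trivial zero of $E\otimes_kk_e$ for some $e$. Note that $M$ is non-zero and torsion-free, so it has infinite length.

If $k$ is finite, this is Corollary \ref{cor:finite}. If $k$ is $p$-adic, choose a $\theta$-minimal cofinite subsystem $E'$ by Lemma \ref{lem:basic}(i). By Corollary \ref{cor:padic}, the system $E'/\fm_RE'$ has a nonsingular zero over some $k_e$. It lifts by Lemma \ref{lem:hensel}.
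\end{proof}

The passage from systems to a single form follows \cite{Lee13}.

\begin{thm}\label{thm:u}
Let $A$ be an equicharacteristic excellent henselian local domain of dimension $d$ with residue field $k$. Let $L$ be a finitely generated extension of $K=\Frac A$ of transcendence degree $m$. Then $u(L)=2^{d+m}u(k)$.
\end{thm}
\begin{proof}
\emph{Upper bound for complete $A$.} By Cohen's theorem we may assume that $A=k[[x_1,\dots,x_d]]$. Say that a field has property $(\gamma)$ if, for every $r\geq 1$, any $r$ quadratic forms in more than $\gamma r$ variables have a non-trivial common zero in it. This property passes to finite extensions by expanding in a basis. If $F$ has $(\gamma)$, then $F(t)$ has $(2\gamma)$. Indeed, substituting polynomials of degree at most $e$ for $N$ variables gives $2re+O(1)$ quadratic equations in $N(e+1)$ unknowns over $F$.

By Theorem \ref{thm:systems}, the compositum $L\cK$ therefore has property $(2^{d+m}u(k))$. It is a union of extensions of $L$ of odd degree. By Springer's theorem \cite[Chapter VII]{Lam05}, every form over $L$ of dimension greater than $2^{d+m}u(k)$ is isotropic.

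\emph{Upper bound in general.} By Popescu's approximation theorem \cite{Pop86}, the completion $\widehat A$ is a domain, and every finitely generated $K$-subalgebra of $\widehat K=\Frac\widehat A$ has a $K$-homomorphism to $K$. Expanding in a $K$-basis of $L$ and inverting the non-zero coefficients, we see that any finitely many non-zero elements of $L\otimes_K\widehat K$ can be specialised simultaneously to non-zero elements of $L$. So $L\otimes_K\widehat K$ is a domain, and a form over $L$ that becomes isotropic over its fraction field is isotropic over $L$. That fraction field is finitely generated of transcendence degree $m$ over $\widehat K$, and the complete case applies.

\emph{Lower bound.} The field $L$ has a valuation with value group $\Z^m$ whose residue field $F_0$ is finite over $K$. Choose a chain of primes $0=\fp_0\subsetneq\dots\subsetneq\fp_d$ in $A$. Suppose that $F_i$ is a finite extension of $\Frac(A/\fp_i)$. By the Krull--Akizuki theorem it has a discrete valuation that dominates $(A/\fp_i)_{\fp_{i+1}}$, with residue field $F_{i+1}$ finite over $\Frac(A/\fp_{i+1})$. Composing these valuations gives a valuation of $L$ with value group isomorphic to $\Z^{d+m}$ and residue field $F_d$ finite over $k$. In particular $u(F_d)=u(k)$.

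Lift an anisotropic diagonal form of dimension $u(k)$ over $F_d$ to a form $\varphi$ over $L$. Choose $t_1,\dots,t_{d+m}\in L$ whose values form a basis of the value group. Then $\varphi\otimes\langle1,t_1\rangle\otimes\dots\otimes\langle1,t_{d+m}\rangle$ is anisotropic. Indeed, it is a sum of $2^{d+m}$ anisotropic multiples of $\varphi$, whose non-zero values have valuations in distinct classes modulo $2$.
\end{proof}

Over a local field of odd characteristic the theorem also has a global consequence.

\begin{cor}
Let $F=\F((t))$ with $\F$ finite of odd characteristic, and let $F\langle x_1,\dots,x_d\rangle^\dagger$ be the ring of overconvergent functions on the closed unit polydisc. Its fraction field has $u$-invariant $2^{d+2}$.
\end{cor}
\begin{proof}
For large odd $e$, any finitely many overconvergent functions lie in
$$\F[[t^{1/e},t^{1/e}x_1,\dots,t^{1/e}x_d]][1/t]\subset F(t^{1/e})\langle x_1,\dots,x_d\rangle^\dagger.$$
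The upper bound follows from Theorem \ref{thm:u} in dimension $d+1$ and Springer's theorem. For a non-square $\epsilon\in\F$, the form $\langle1,-\epsilon\rangle\otimes\langle1,t\rangle\otimes\langle1,x_1\rangle\otimes\dots\otimes\langle1,x_d\rangle$ is anisotropic over $F((x_1))\cdots((x_d))$. This gives the lower bound.
\end{proof}

\section{Towards other local rings}

Theorem \ref{thm:model} holds for every perfect residue field of characteristic different from $2$. The arithmetic of $k$ enters only through the existence of nonsingular zeros of minimal systems. For $k=\overline{\F}_p$ with $p$ odd, Proposition \ref{prop:count} and the arguments above give
$$2^d\leq u(\overline{\F}_p((x_1,\dots,x_d)))\leq2^{d+1},$$
and they do not decide the exact value.

The assumption of equal characteristic is needed for the change of coordinates in Lemma \ref{lem:locus}. Over $\Z_p[[x_2,\dots,x_d]]$ the first coordinate of our projections would have to be $p$, and the set $Z$ may contain a component lying over the divisor $p=0$ of $\Spec S_j$. We expect the fraction field of this ring to have $u$-invariant $2^{d+1}$ as well, but we do not prove it here.

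\end{document}
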